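\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fJ}{\mathfrak J}

\newtheorem{Theorem}{Theorem}
\numberwithin{Theorem}{section}
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{The Hasse principle for random diagonal forms in $k+3$ variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{primary: 11D72, secondary: 11P55, 14G12}

\begin{abstract}
We prove that almost all equations $a_1x_1^k+\dots+a_sx_s^k=0$, ordered by the size of their integer coefficients, satisfy the Hasse principle as soon as $s\geq k+3$. The previous bound, due to Br\"udern and Dietmann, was $s \geq 3k+2$, and the conjectured range is $s\geq k+1$. We view an insoluble equation as a random lattice which misses a thin set, and bound the probability of this event by a second moment. The main new ingredient is an essentially sharp moment estimate for the number of pairs of smooth numbers $x,y$ for which $\alpha x^k+\beta y^k$ is close to an integer.
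\end{abstract}

\maketitle

\section{Introduction}

Diagonal forms are a classical testing ground for local-to-global principles. Let $k\geq 3$, and for $a=(a_1,\dots,a_s)\in\Z^s$ consider the equation
\begin{equation}\label{diag}
F_a(x):=a_1x_1^k+\dots+a_sx_s^k=0.
\end{equation}
Write $|\cdot|$ for the maximum norm. We call $a$ \emph{locally soluble} if (\ref{diag}) has a non-zero solution over $\R$ and over every $\Q_p$. We say that $a$ \emph{fails the Hasse principle} if it is locally soluble, but (\ref{diag}) has no non-zero solution in $\Z^s$.

If no $a_i$ vanishes, (\ref{diag}) defines a smooth hypersurface, which is Fano exactly when $s\geq k+1$. A conjecture of Colliot-Th\'el\`ene predicts that smooth Fano hypersurfaces of dimension at least $3$ never fail the Hasse principle (see~\cite{PV}). For large $k$, the circle method reaches an individual equation (\ref{diag}) when $s$ is about $k\log k$ (see~\cite{W92}).

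One can ask how many variables are needed for a \emph{random} equation. For the family of all hypersurfaces of a given degree and dimension, this question was posed by Poonen and Voloch~\cite{PV}. It was answered in the Fano range by Browning, Le Boudec and Sawin~\cite{BLS}, apart from cubic surfaces, which were recently treated by Browning and Zanoli~\cite{BZ}. These works average over all $\binom{s+k-1}{k}$ coefficients, and say nothing about the diagonal family, which has only $s$. For that family, the best result we know of for general $k$ is the following:

\begin{Theorem}\label{BDthm}(Br\"udern--Dietmann~\cite{BD}) If $s\geq 3k+2$, then the proportion of $a\in\Z^s$ with $|a|\le A$ which fail the Hasse principle tends to $0$ as $A\to\infty$.
\end{Theorem}

The corresponding problem for diagonal \emph{inequalities} with random real coefficients has been solved for $s\geq k+1$ by Sun, Wang and Zhao~\cite{SWZ}.

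Our main result (Theorem~\ref{main}) replaces $3k+2$ by $k+3$. This settles the question in every degree for all of the Fano range except $s=k+1$ and $s=k+2$, which we do not reach.

The plan of the proof parallels that of the random Minkowski theorem of Athreya and Margulis~\cite{AM}: a random unimodular lattice misses a set of volume $V$ with probability $O(1/V)$. In dimension at least $3$ they deduce this from Rogers' formula~\cite{Rogers}, in which independent pairs of vectors contribute $V^2$ to the second moment and proportional pairs contribute $O(V)$. Since no convexity is needed, the set can be designed to suit the application. Our random lattice is $a^{\perp}\cap\Z^s$, and our set consists of vectors $(x_1^k,\dots,x_s^k)$ in which every $x_i$ is a product of many small primes. This choice allows us to prove a substitute for Rogers' formula (Theorem~\ref{moment}).

\subsection{Organization} Section~\ref{results} contains the statements. In section~\ref{approx} we study those $\alpha$ for which $\alpha(x^k-y^k)$ is often near an integer. Section~\ref{moments}, which can be read on its own, contains the proof of the moment estimate. We deduce Theorem~\ref{main} in section~\ref{solubility}, and discuss what remains open in section~\ref{questions}.

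\subsection{Acknowledgements:} Several ideas used below are borrowed. Br\"udern and Dietmann~\cite{BD} already combined a mean square over the coefficients with lower bounds for typical singular series. Extracting a prime factor from smooth variables by H\"older's inequality is the basis of the iterative method of Vaughan~\cite{V89} and Wooley~\cite{W92}, extended to fractional moments in~\cite{W95}. Lemma~\ref{dichotomy} is a simple form of the broad--narrow dichotomy of~\cite{BG}, and iterations of weighted geometric means are familiar from efficient congruencing~\cite{W12} and decoupling~\cite{BDG}. Lemma~\ref{inverse} uses the Hilbert--Szemer\'edi cube argument, and our treatment of the major arcs is standard~\cite{Vbook}.

\section{Statement of results}\label{results}

\begin{Theorem}\label{main} Let $k\geq3$, $s\geq k+3$ and $\epsilon>0$. There is an $\eta>0$ such that, with $O_{k,s,\epsilon}(A^{s-\eta})$ exceptions, every locally soluble $a\in\Z^s$ with $|a|\le A$ admits a solution $x\in\Z^s$ of (\ref{diag}) with
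$$0<|x|\le A^{\frac{1}{s-k}+\epsilon}.$$
\end{Theorem}

\begin{Cor}\label{hasse} Let $k\geq 3$ and $s\geq k+3$. There is an $\eta>0$ such that only $O_{k,s}(A^{s-\eta})$ vectors $a\in\Z^s$ with $|a|\le A$ fail the Hasse principle.
\end{Cor}

\noindent\textbf{Remark:} The locally soluble equations have positive density (see~\cite{BBL}), so these statements apply to almost all locally soluble equations. The exponent $1/(s-k)$ is the expected one, since the heuristic number of solutions with $|x|\le B$ is $B^{s-k}/A$.

\medskip

To state the moment estimate, let $\T=\R/\Z$ and let $\|\cdot\|$ denote distance to the nearest integer. For $P\geq3$, let $\cP$ be the set of primes in $(P/2,P]$. Let $\cA_n$ be the set of products of $n$ elements of $\cP$, with repetitions allowed, and put $\cA_0=\{1\}$. For integers $m,n\geq0$ and $c\geq1$, and for $(\alpha,\beta)\in\T^2$, define
$$Z_{m,n,c}(\alpha,\beta)=\{(x,y)\in\cA_m\times\cA_n:\|\alpha x^k+\beta y^k\|\le P^{-c}\},$$
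and let $M_{m,n,c}(\alpha,\beta)$ be the cardinality of this set.

\begin{Theorem}\label{moment} Let $r>k+2$ be real. There is a constant $K=K(k,r)$ such that for all integers $n\geq1$ and $c\geq 2n$,
$$\int_{\T^2}M_{n,n,c}^r\ll_{k,r,n,c}P^K(V^2+V),\qquad\mbox{where } V=P^{n(r-k)-c}.$$
\end{Theorem}

The point is that $K$ does not depend on $n$. The variables have size about $P^n$, so the loss $P^K$ is an arbitrarily small power of their size. As in Rogers' formula, $V^2$ accounts for independent vectors and $V$ for proportional ones.

Throughout, $e(z)=e^{2\pi iz}$, and integrals over $\T$ and $\T^2$ are taken with respect to Haar probability measure. We will often use the fact that surjective endomorphisms of a torus preserve this measure.

\section{Upper bounds and rational approximation}\label{approx}

In this section $B$ is large, $0<\delta\le B^{-2}$, and implied constants depend only on $k$ and $s$. Put
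$$E(\alpha)=\#\{(x,y)\in\Z^2:1\le x,y\le B,\ \|\alpha(x^k-y^k)\|\le\delta\}.$$
For $1\le Q\le B^{1/3}$, let $\fM(Q)\subset\T$ be the union of the arcs
$$|\alpha-b/q|\le Q\delta B^{-k},\qquad 1\le b\le q\le Q,\quad (b,q)=1.$$
These arcs are disjoint.

\begin{lemma}\label{inverse} Let $\sigma=2^{-k-2}$. If $\alpha\notin\fM(B^{1/3})$, then $E(\alpha)<2B^{2-\sigma}$.
\end{lemma}

\noindent\textbf{Proof:} Suppose $E(\alpha)\geq2B^2/Y$, where $Y=B^\sigma$. Fixing a popular value of $y$, we find $\gamma\in\T$ and a set $Z$ of at least $B/Y$ integers in $(B/Y,B]$ such that $\|\alpha x^k-\gamma\|\le\delta$ for all $x\in Z$.

There are at least $B/(2Y)$ gaps between consecutive elements of $Z$, and at most $B/(4Y)$ of them exceed $4Y$. Hence $|Z\cap(Z-h_1)|\geq B/(16Y^2)$ for some $1\le h_1\le4Y$. Applying this argument $k$ times in succession, we obtain positive integers $h_j\ll Y^{2^{j-1}}$ and an integer $x$ such that $x+\sum_{j\in I}h_j\in Z$ for every $I\subset\{1,\dots,k\}$. Note that $h_1\cdots h_k\ll B^{1/4}$.

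For $1\le j\le k$, let $d_j$ be the $j$-fold difference of the function $z\mapsto z^k$ at $x$, with steps $h_1,\dots,h_j$. By the mean value theorem, $d_j\asymp h_1\cdots h_jx^{k-j}$. Let $d_0=(\max Z)^k-(\min Z)^k$, so that $(B/Y)^k\ll d_0\le B^k$. Since $Y^k\le B^{1/4}$, these positive integers satisfy
$$\|\alpha d_j\|\ll\delta\quad(0\le j\le k),\qquad d_j/d_{j+1}\ll B^{5/4}\quad(0\le j<k).$$

Put $q=d_k\ll B^{1/4}$, and write $q\alpha=b+\zeta$ with $b\in\Z$ and $|\zeta|\ll\delta$. We claim that $|\zeta|\ll q\delta/d_j$ for every $j$. This is true for $j=k$. If it is true for $j+1$, then $|\zeta|d_j\ll q\delta B^{5/4}\ll B^{-1/2}$, and so $|\zeta|d_j=\|q\alpha d_j\|\ll q\delta$. This proves the claim. The case $j=0$ gives $|\alpha-b/q|\ll\delta B^{1/4-k}$, whence $\alpha\in\fM(B^{1/3})$.\qed\medskip

Near a rational number, the size of $E$ is governed by a congruence. Define
$$\kappa(q)=q^{-2}\#\{(x,y)\bmod q:x^k\equiv y^k\},\qquad S(q,b)=\sum_{x\bmod q}e(bx^k/q).$$
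The function $\kappa$ is multiplicative. For a prime power $p^l$, with $l=ik+j$ and $1\le j\le k$, put
$$\psi(p^l)=p^{-i-\min(j,2)/2}.$$
Note that $\psi(p^l)\le p^{-l/k}$.

\begin{lemma}\label{complete} We have $\kappa(p^l)\ll\psi(p^l)^2$, and $p^{-l}|S(p^l,b)|\ll\psi(p^l)$ if $p\nmid b$. Moreover,
\begin{equation}\label{psisum}
\sum_{l\geq1}p^{l(1+\frac1{2k})}\psi(p^l)^{k+2}\ll p^{-4/3}.
\end{equation}
\end{lemma}

\noindent\textbf{Proof:} There are at most $2k$ roots of $z^k\equiv1$ modulo a prime power. If $x^k\equiv y^k \pmod{p^l}$, then either $p^{i+1}$ divides $x$ and $y$, or they have the same valuation $h\le i$ and $(x/y)^k\equiv 1\pmod{p^{l-hk}}$. Therefore
$$\kappa(p^l)\le p^{-2i-2}+2k\sum_{h=0}^ip^{-2h-(l-hk)}\ll p^{-2i-2}+p^{-2i-j}.$$
Next let $q=p^l$ and $p\nmid b$. We have $S(q,bz^k)=S(q,b)$ for all units $z$, and $bz^k$ takes at least $q/(4k)$ values modulo $q$. Since $\sum_{b'\bmod q}|S(q,b')|^2=q^3\kappa(q)$, it follows that $|S(q,b)|^2\le4kq^2\kappa(q)$.

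Finally, the term $l=1$ of (\ref{psisum}) is at most $p^{7/6-5/2}=p^{-4/3}$, and the terms $2\le l\le k$ are at most $p^{-3/2}$. Replacing $l$ by $l+k$ multiplies a term by $p^{-3/2}$.\qed\medskip

\begin{Prop}\label{prune} If $s\geq k+3$ and $1\le Q\le B^{1/3}$, then
$$\int_{\fM(B^{1/3})\setminus\fM(Q)}E(\alpha)^{s/2}\,d\alpha\ll\delta B^{s-k}Q^{-\frac1{2k}}.$$
\end{Prop}

\noindent\textbf{Proof:} Let $\alpha=b/q+\xi$ lie on one of the arcs of $\fM(B^{1/3})$. Put $t=|\xi|B^k/\delta\le B^{1/3}$ and $W=B(1+t)^{-1/k}\gg B^{8/9}$. Suppose $(x,y)$ is counted by $E(\alpha)$, with $x\geq y$, and let $h=x^k-y^k$. Then $\|bh/q\|\le(1+t)\delta<1/q$, so $q\mid h$. As $|\xi h|<1/2$, we deduce that $|\xi h|\le\delta$, and thus $h\le2W^k$. Hence
$$x-y\le\min(x,2W^kx^{1-k})\ll W(1+x/W)^{-2}.$$
The number of such pairs in a given pair of residue classes modulo $q$ is $\ll B/q+W^2/q^2\ll W^2/q^2$. So
$$E(\alpha)\ll B^2\kappa(q)(1+t)^{-2/k}.$$
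Outside $\fM(Q)$ we have $q(1+t)>Q$, so our integral is
$$\ll\delta B^{s-k}Q^{-\frac1{2k}}\sum_{q\geq1}q^{1+\frac1{2k}}\kappa(q)^{s/2}\int_0^\infty(1+t)^{\frac1{2k}-\frac sk}\,dt.$$
The last integral converges, and the sum has a convergent Euler product by Lemma~\ref{complete}.\qed

\section{Moments of counting functions}\label{moments}

Fix $r>k+2$. In this section implied constants may depend on $k,r,m,n,c$, but not on $P$.

We first describe the idea in terms of equation (\ref{diag}). H\"older's inequality lets us assume that a prime $p$ divides $x_2,\dots,x_s$ and does not divide $x_1$. Then $p^k\mid a_1$. After division by $p^k$ we are left with an equation of the same shape \emph{in the same number of variables}, in which one coefficient and $s-1$ variables have become smaller. Since no variable is used up, the step can be repeated many times. The next two lemmas carry it out.

\begin{lemma}\label{dichotomy} Let $\cQ\subset\cP$, and let $Z_p$, $p\in\cQ$, be subsets of a finite set $Z$ with $\sum_{p\in\cQ}|Z_p|\geq|Z|/2$. Then
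$$|Z|^r\ll\sum_{p\in\cQ}|Z_p|^r+P^{r-2}\sum_{p\in\cQ}|Z\setminus Z_p|\,|Z_p|^{r-1}.$$
\end{lemma}

\noindent\textbf{Proof:} If some $|Z_p|\geq|Z|/2$, the first sum suffices. Otherwise $|Z|\le2|Z\setminus Z_p|$ for every $p\in\cQ$, while H\"older's inequality gives $|Z|^{r-1}\ll P^{r-2}\sum_{p\in\cQ}|Z_p|^{r-1}$.\qed\medskip

\begin{lemma}\label{shift} Let $c\geq k+1$, $p\in\cP$, $p\nmid x$ and $\phi\in\T$. There is at most one residue $j$ modulo $p^k$ with $\|\phi+jx^k/p^k\|\le P^{-c}$, and there is none unless $\|p^k\phi\|\le P^{-(c-k)}$.
\end{lemma}

\noindent\textbf{Proof:} The points $jx^k/p^k$ are distinct and are spaced $p^{-k}>2P^{-c}$ apart. For the second assertion, multiply by $p^k$.\qed\medskip

The iteration will branch, and along a few branches the parameter $c$ will run out early. We control these with an exponential weight. The function
$$\lambda\mapsto\Big(1-\frac1r\Big)e^{-\lambda}+\frac1re^{(k+1)\lambda}$$
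has value $1$ and derivative $(k+2-r)/r<0$ at the origin. Fix $\lambda>0$ at which it is at most $1$. Put
$$g(m,c)=K_0e^{\lambda(m-c)},$$
where $K_0=K_0(k,r)$ is so large that
\begin{equation}\label{gboundary}
g(m,c)\geq km+2k\qquad(m\geq0,\ c\le k).
\end{equation}
Then $g$ is increasing in $m$, and by the choice of $\lambda$,
\begin{equation}\label{gsuper}
\Big(1-\frac1r\Big)g(m-1,c)+\frac1rg(m+1,c-k)\le g(m,c).
\end{equation}

\subsection{Proportional pairs} Define
$$N_{m,c}(\gamma)=\#\{w\in\cA_m:\|\gamma w^k\|\le P^{-c}\},\qquad I(m,c)=\int_\T N_{m,c}^r.$$

\begin{Prop}\label{rankone} For all $m\geq0$ and $c\geq1$,
$$I(m,c)\ll P^{m(r-k)-c+g(m,c)}.$$
\end{Prop}

\noindent\textbf{Proof:} We use induction on $c$, and for fixed $c$ on $m$. If $c\le k$, the bound follows from $I(m,c)\le P^{mr}$ and (\ref{gboundary}). If $m=0$, then $I(m,c)\le2P^{-c}$. So let $c\geq k+1$ and $m\geq1$.

Let $Z$ be the set counted by $N_{m,c}(\gamma)$, and let $Z_p$ consist of its elements divisible by $p$. The sets $Z_p$, $p\in\cP$, cover $Z$, and $|Z_p|=N_{m-1,c}(p^k\gamma)$. This last quantity is unchanged by the shifts $\gamma\mapsto\gamma+j/p^k$. By Lemma~\ref{shift}, the average of $|Z\setminus Z_p|$ over these shifts is at most $p^{-k}N_{m,c-k}(p^k\gamma)$. Thus
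$$\int_\T|Z\setminus Z_p|\,|Z_p|^{r-1}\le p^{-k}\int_\T N_{m,c-k}\,N_{m-1,c}^{r-1}.$$
Lemma~\ref{dichotomy} and H\"older's inequality now give
$$I(m,c)\ll P\,I(m-1,c)+P^{r-1-k}I(m,c-k)^{\frac1r}I(m-1,c)^{1-\frac1r}.$$
Insert the inductive bounds. The first term is acceptable since $r-k\geq1$. The second is acceptable by (\ref{gsuper}), the monotonicity of $g$, and the identity
$$(r-1-k)+\frac kr-\Big(1-\frac1r\Big)(r-k)=0.$$
\qed\medskip

We will use this as follows. Let $Z'\subset Z_{m,n,c}(\alpha,\beta)$ be a non-empty set of mutually proportional pairs. They are the multiples $w(x_0,y_0)$ of one coprime pair, where $x_0\in\cA_{m-h}$, $y_0\in\cA_{n-h}$ and $w\in\cA_h$ for some fixed $h\le\min(m,n)$. Hence
\begin{equation}\label{line}
|Z'|\le N_{h,c}(\alpha x_0^k+\beta y_0^k).
\end{equation}

\subsection{Independent pairs} Let $M^*_{m,n,c}$ equal $M_{m,n,c}$ at points where $Z_{m,n,c}$ contains two non-proportional pairs, and $0$ elsewhere. Put
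$$J(m,n,c)=\int_{\T^2}(M^*_{m,n,c})^r.$$

\begin{Prop}\label{ranktwo} For all $m,n\geq0$ and $c\geq1$, writing $\ell=m+n$, we have
$$J(m,n,c)\ll P^{\ell(r-k)-2c+r+g(\ell,c)}.$$
\end{Prop}

\noindent\textbf{Proof:} We use induction on $c$, and for fixed $c$ on $\ell$. If $c\le k$, the bound follows from $J\le P^{\ell r}$ and (\ref{gboundary}). If $\ell=0$, then $J=0$. So let $c\geq k+1$ and, by symmetry, $m\geq1$.

Write $Z=Z_{m,n,c}(\alpha,\beta)$ and $Z_p=\{(x,y)\in Z:p\mid x\}$. The sets $Z_p$, $p \in \cP$, cover $Z$. Let $\cQ=\cQ(\alpha,\beta)$ be the set of $p\in\cP$ for which $Z_p$ contains two non-proportional pairs. The map $(x,y)\mapsto(x/p,y)$ is a bijection from $Z_p$ to $Z_{m-1,n,c}(p^k\alpha,\beta)$, so
$$M^*_{m-1,n,c}(p^k\alpha,\beta)=\begin{cases}|Z_p|&\mbox{if }p\in\cQ,\\0&\mbox{otherwise.}\end{cases}$$
Split the set where $M^*_{m,n,c}>0$ into the part $\Omega_1$ on which $\sum_{p\in\cQ}|Z_p|\geq|Z|/2$, and the remaining part $\Omega_2$.

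\medskip

\noindent\emph{The integral over $\Omega_1$.} By Lemma~\ref{dichotomy}, this is
$$\ll P\,J(m-1,n,c)+P^{r-2}\sum_{p\in\cP}T_p,$$
where
$$T_p=\int_{\T^2}|Z\setminus Z_p|\,M^*_{m-1,n,c}(p^k\alpha,\beta)^{r-1}\,d\alpha\,d\beta.$$
Average over the shifts $\alpha\mapsto\alpha+j/p^k$, apply Lemma~\ref{shift} with $\phi=\alpha x^k+\beta y^k$, and then rename $p^k\alpha$ as $\alpha$. This gives
$$T_p\le p^{-k}\int_{\T^2}\#\{(x,y)\in\cA_m\times\cA_n:(x,py)\in Z_{m,n+1,c-k}\}\,(M^*_{m-1,n,c})^{r-1}.$$
An element of $\cA_{n+1}$ can be written as $py$ in at most $n+1$ ways. So the sum over $p$ is absorbed into the second variable:
$$\sum_{p\in\cP}T_p\ll P^{-k}\int_{\T^2}M_{m,n+1,c-k}\,(M^*_{m-1,n,c})^{r-1}.$$
Multiplying both coordinates by a fixed prime in $\cP$ maps $Z_{m-1,n,c}(\alpha,\beta)$ into $Z_{m,n+1,c-k}(\alpha,\beta)$. Therefore $M_{m,n+1,c-k}=M^*_{m,n+1,c-k}$ wherever the last integrand is non-zero. By H\"older's inequality, the integral over $\Omega_1$ is
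$$\ll P\,J(m-1,n,c)+P^{r-2-k}J(m,n+1,c-k)^{\frac1r}J(m-1,n,c)^{1-\frac1r}.$$
Insert the inductive bounds. The first term is acceptable since $r-k\geq1$. The second is acceptable by (\ref{gsuper}) and the identity
$$(r-2-k)+\frac{(r-k)+2k}{r}-\Big(1-\frac1r\Big)(r-k)=0.$$

\medskip

\noindent\emph{The integral over $\Omega_2$.} Here some $p\notin\cQ$ has $|Z_p|\geq|Z|/(2P)$. Applying (\ref{line}) to $Z_p$, we obtain
$$|Z|\le2P\,N_{h,c}(\alpha x_0^k+\beta y_0^k)$$
for some $h$ and some $(x_0,y_0)\in\cA_{m-h}\times\cA_{n-h}$. Since $M^*_{m,n,c}>0$, the set $Z$ also contains a pair $(x,y)$ which is not proportional to $(x_0,y_0)$. For any two such pairs,
$$(\alpha,\beta)\mapsto(\alpha x_0^k+\beta y_0^k,\ \alpha x^k+\beta y^k)$$
is a surjective endomorphism of $\T^2$. Hence the integral of $N_{h,c}(\alpha x_0^k+\beta y_0^k)^r$ over the set $\|\alpha x^k+\beta y^k\|\le P^{-c}$ equals $2P^{-c}I(h,c)$.

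There are at most $P^{\ell-2h}$ choices of $(x_0,y_0)$ and at most $P^\ell$ choices of $(x,y)$. By Proposition~\ref{rankone}, the integral over $\Omega_2$ is
$$\ll\sum_{h\le\min(m,n)}P^{r+2\ell+h(r-k-2)-2c+g(h,c)}.$$
This is acceptable, because $2\ell+h(r-k-2)\le\ell(r-k)$ and $g(h,c)\le g(\ell,c)$.\qed

\subsection{Proof of Theorem~\ref{moment}} At a point where $M_{n,n,c}\neq M^*_{n,n,c}$, the bound (\ref{line}) applies to the whole of $Z_{n,n,c}$. Thus
$$\int_{\T^2}M_{n,n,c}^r\le J(n,n,c)+\sum_{h=0}^nP^{2(n-h)}I(h,c).$$
Since $c\geq2n$, we have $g(h,c)\le g(2n,c)\le K_0$. Also $2(n-h)+h(r-k)\le n(r-k)$. Propositions~\ref{rankone} and~\ref{ranktwo} give the theorem with $K=r+K_0$.\qed

\section{Solubility results}\label{solubility}

We now prove Theorem~\ref{main}. There are two parts: an upper bound for a variance, and a lower bound for a main term.

Let $\sigma$ be as in Lemma~\ref{inverse}. Fix a rational number $r$ with
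$$s-\frac12\le r<s,\qquad\frac1{r-k}<\frac1{s-k}+\epsilon.$$
Then $r>k+2$; let $K$ be the constant of Theorem~\ref{moment}. Fix $n\geq4$ such that $c:=n(r-k)$ is an integer and
\begin{equation}\label{nchoice}
n\sigma(s-r)\geq K+2k+1,\qquad\frac{n+1}{c}<\frac1{s-k}+\epsilon.
\end{equation}
Implied constants may now depend on $k,s,r,n$. For large $A$, put
$$P=(2A)^{1/c},\quad\delta=P^{-c}=\frac1{2A},\quad B=P^{n+1},\quad Q=P^{1/6},\quad L=\delta B^{s-k}.$$
Then $B\le A^{1/(s-k)+\epsilon}$. As $c\geq5n/2\geq2n+2$, we have $\delta\le B^{-2}$, so section~\ref{approx} applies. Note also that $L=B^{s-r}P^{r-k}$.

For $\alpha \in \T$ and measurable $\Omega\subset\T$, define
$$f(\alpha)=\sum_{1\le u\le P}\ \sum_{w\in\cA_n}e(\alpha u^kw^k),\qquad R_a(\Omega)=\int_\Omega f(a_1\alpha)\cdots f(a_s\alpha)\,d\alpha.$$
By orthogonality, if $R_a(\T)\neq0$ then (\ref{diag}) has a solution with $1\le x_i\le B$ for all $i$. Write $\fM=\fM(Q)$.

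\subsection{Upper bound for the variance:}

\begin{lemma}\label{variance} We have
$$\sum_{|a|\le A}|R_a(\T)-R_a(\fM)|^2\ll A^sL^2Q^{-1/k}.$$
\end{lemma}

\noindent\textbf{Proof:} Let $\Phi(\gamma)=\max(0,1-\|\gamma\|/\delta)$. Its Fourier coefficients
$$\widehat\Phi(j)=\delta\left(\frac{\sin\pi j\delta}{\pi j\delta}\right)^2$$
are non-negative and summable, and are $\gg1/A$ for $|j|\le A$. Put
$$G(\alpha,\beta)=\sum_{j\in\Z}\widehat\Phi(j)f(j\alpha)\overline{f(j\beta)}=\sum_{u,u'\le P}\ \sum_{w,w'\in\cA_n}\Phi\big(\alpha(uw)^k-\beta(u'w')^k\big)\geq0.$$
Expanding the square, we find that
\begin{equation}\label{expand}
A^{-s}\sum_{|a|\le A}|R_a(\Omega)|^2\ll\sum_{a\in\Z^s}\widehat\Phi(a_1)\cdots\widehat\Phi(a_s)|R_a(\Omega)|^2=\int_{\Omega\times\Omega}G^s.
\end{equation}
An integer $x\le B$ has $O(1)$ prime factors in $\cP$, and so has $O(1)$ representations as $uw$. Thus $G(\alpha,\alpha)\ll E(\alpha)$, and the Cauchy--Schwarz inequality in $j$ gives
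\begin{equation}\label{GE}
G(\alpha,\beta)\ll E(\alpha)^{1/2}E(\beta)^{1/2}.
\end{equation}

First take $\Omega=\fM(B^{1/3})\setminus\fM$. By (\ref{GE}) and Proposition~\ref{prune}, the right-hand side of (\ref{expand}) is $\ll L^2Q^{-1/k}$.

Next take $\Omega=\T\setminus\fM(B^{1/3})$. By (\ref{GE}) and Lemma~\ref{inverse}, $G\ll B^{2-\sigma}$ on $\Omega\times\Omega$. On all of $\T^2$ we have
$$G(\alpha,\beta)\le\sum_{u,u'\le P}M_{n,n,c}(u^k\alpha,-u'^k\beta).$$
Our choice of $c$ makes $V=1$ in Theorem~\ref{moment}, so the triangle inequality in $L^r$ yields $\int_{\T^2}G^r\ll P^{2r+K}$. Therefore, by (\ref{nchoice}),
$$\int_{\Omega\times\Omega}G^s\ll B^{(2-\sigma)(s-r)}P^{2r+K}=L^2B^{-\sigma(s-r)}P^{2k+K}\le L^2/P.$$
The two sets $\Omega$ partition $\T\setminus\fM$, and the lemma follows.\qed

\subsection{Lower bound for the main term:} For $a$ with no zero coordinate, put
$$T_a(q)=\sum_{\substack{b\bmod q\\(b,q)=1}}\ \prod_{i=1}^s\frac{S(q,a_ib)}{q}.$$
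By the Chinese remainder theorem $T_a$ is multiplicative, and by orthogonality
\begin{equation}\label{localcount}
\sum_{l=0}^hT_a(p^l)=p^{-h(s-1)}\#\{x\bmod p^h:F_a(x)\equiv0\}.
\end{equation}
Suppose $p$ divides at most one of the $a_i$. Since $s-1\geq k+2$, Lemma~\ref{complete} gives
\begin{equation}\label{goodp}
\sum_{l\geq1}p^{\frac l{2k}}|T_a(p^l)|\le Cp^{-4/3},
\end{equation}
with $C=C(k,s)$. Fix an integer $p_0\geq k$ with $Cp_0^{-4/3}\le1/2$. Call $p$ \emph{bad} if $p\le p_0$ or if $p$ divides at least two of the $a_i$. Let $e_p$ be the exponent of $p$ in $a_1\cdots a_s$, and put
$$D(a)=\prod_{p\ \mathrm{bad}}p^{e_p},\qquad H=Q^{\frac1{40ks}}.$$
We call $a$ \emph{regular} if $A/H\le|a_i|\le A$ for all $i$, and $D(a)\le H$.

\begin{lemma}\label{regular} All but $O(A^sH^{-1/3})$ vectors $a$ with $|a|\le A$ are regular.
\end{lemma}

\noindent\textbf{Proof:} The first condition excludes $O(A^s/H)$ vectors. If $D(a)=D$, then $D=D_1\cdots D_s$ with $D_i\mid a_i$. There are $O(D^{1/6})$ such factorizations, and each accounts for at most $(2A)^s/D$ vectors with non-zero coordinates. Since $(p_0!)^2D$ is squarefull, there are $O(X^{1/2})$ possible values $D\le X$. Summing over $D>H$ gives the result.\qed\medskip

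\begin{lemma}\label{series} If $a$ is regular and locally soluble, then
$$\sum_{q\geq1}q^{\frac1{2k}}|T_a(q)|\ll H^2,\qquad\fS(a):=\sum_{q\geq1}T_a(q)\gg H^{-3s}.$$
\end{lemma}

\noindent\textbf{Proof:} Both sums are Euler products. By (\ref{goodp}), the primes which are not bad contribute a factor $\asymp1$ to each.

Let $p$ be bad. Cancelling common factors in Lemma~\ref{complete} shows that $p^{-l}|S(p^l,b)|\ll p^{-l/k}(p^l,b)^{1/k}$ for every $b$. Hence $|T_a(p^l)|\ll p^{l(1-s/k)+e_p/k}$, and the factor of the first sum at $p$ is $O(p^{e_p})$. The product of these factors is $O(D(a)^2)$.

For the lower bound, choose a solution $x\in\Z_p^s$ of (\ref{diag}) in which some $x_j$ is a unit. Let $\tau$ be the exponent of $p$ in $ka_j$. If the other $s-1$ coordinates are changed by arbitrary multiples of $p^{2\tau+1}$, then Hensel's lemma allows us to solve for $x_j$ again. By (\ref{localcount}), the factor of $\fS(a)$ at $p$ is at least $p^{-(2\tau+1)(s-1)}$. This is at least $p^{-3se_p}$ if $p>p_0$, and is $\gg p^{-3se_p}$ if $p\le p_0$. So $\fS(a)\gg D(a)^{-3s}$.\qed\medskip

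We turn to the real place. Put
$$v(\xi)=\sum_{w\in\cA_n}\int_0^Pe(\xi w^kz^k)\,dz=\int_0^\infty\rho(z)e(\xi z^k)\,dz,\qquad\rho(z)=\sum_{\substack{w\in\cA_n\\Pw\geq z}}\frac1w.$$
Integration by parts gives $v(\xi)\ll B(1+B^k|\xi|)^{-1/k}$. Thus for regular $a$,
\begin{equation}\label{vbound}
v(a_1\xi)\cdots v(a_s\xi)\ll B^s(1+AB^k|\xi|/H)^{-s/k},
\end{equation}
and the integral $\fJ(a)=\int_\R v(a_1\xi)\cdots v(a_s\xi)\,d\xi$ converges absolutely.

\begin{lemma}\label{integral} If $a$ is regular and the $a_i$ are not all of one sign, then
$$\fJ(a)\gg LH^{-2s}(\log P)^{-ns}.$$
\end{lemma}

\noindent\textbf{Proof:} Let $\nu$ be the image under $F_a$ of the measure $\rho(z_1)\cdots\rho(z_s)\,dz$ on $(0,\infty)^s$. Its Fourier transform is integrable by (\ref{vbound}), so $\nu$ has a continuous density, and
$$\fJ(a)=\lim_{h\to0^+}\frac{\nu([-h,h])}{2h}.$$
Let $B_0=2^{-n}B$. On $(0,B_0]$, Chebyshev's estimate gives $\rho\geq|\cA_n|P^{-n}\gg(\log P)^{-n}$.

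We may assume that $a_1>0>a_2$. Consider the box
$$\frac{B_0}{4H}\le z_2\le\frac{B_0}{2H},\qquad0<z_i\le\frac{B_0}{8sH^2}\quad(3\le i\le s),$$
which has volume $\gg B^{s-1}H^{-2s}$. On this box $\sum_{i\geq3}|a_i|z_i^k\le\frac12|a_2|z_2^k$, and so
$$\frac12|a_2|z_2^k\le-\sum_{i\geq2}a_iz_i^k\le2A\Big(\frac{B_0}{2H}\Big)^k\le\frac14a_1B_0^k.$$
Hence $F_a(z)=0$ has a root $z_1\in(0,B_0)$. For small $h$, the set of $z_1\in(0,B_0)$ with $|F_a(z)|\le h$ has length at least $2h/(kAB^{k-1})$. Integrating over the box proves the lemma.\qed\medskip

\begin{lemma}\label{major} Suppose $a$ is regular and locally soluble, and the $a_i$ are not all of one sign. If $A$ is large, then $|R_a(\fM)|\geq LQ^{-\frac1{4k}}$.
\end{lemma}

\noindent\textbf{Proof:} Let $\alpha=b/q+\xi$ lie on an arc of $\fM$, so that $|a_i\xi|B^k\le Q$. Since $q\le Q<P/2$, every $w\in\cA_n$ is coprime to $q$, and $S(q,a_ibw^k)=S(q,a_ib)$. Splitting the sum over $u$ into residue classes modulo $q$ and using partial summation, we get
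$$\sum_{u\le P}e(a_i\alpha u^kw^k)=\frac{S(q,a_ib)}q\int_0^Pe(a_i\xi w^kz^k)\,dz+O(Q^2).$$
Therefore $f(a_i\alpha)=q^{-1}S(q,a_ib)v(a_i\xi)+O(BQ^2/P)$. The measure of $\fM$ is $O(Q^3\delta B^{-k})$, so
$$R_a(\fM)=\sum_{q\le Q}T_a(q)\int_{|\xi|\le Q\delta B^{-k}}v(a_1\xi)\cdots v(a_s\xi)\,d\xi+O(L/Q).$$
By (\ref{vbound}), the integral here is $O(HL)$, and differs from $\fJ(a)$ by $O(H^sLQ^{-1/k})$. Together with Lemma~\ref{series}, this gives
$$R_a(\fM)=\fS(a)\fJ(a)+O\big(LH^{s+2}Q^{-\frac1{2k}}\big).$$
Now $H^{s+2}\le H^{5s}=Q^{1/(8k)}$. The error term is thus $O(LQ^{-3/(8k)})$, while the main term is $\gg LQ^{-1/(8k)}(\log P)^{-ns}$ by Lemmas~\ref{series} and~\ref{integral}.\qed\medskip

\noindent\textbf{Proof of Theorem~\ref{main}:} Let $\Sigma$ be the set of regular, locally soluble $a$ for which (\ref{diag}) has no solution with $0<|x|\le B$. By Lemma~\ref{regular}, it is enough to bound $|\Sigma|$.

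Let $\Sigma'\subset\Sigma$ consist of the vectors whose coordinates are not all of one sign. If $k$ is even, then $\Sigma'=\Sigma$ by solubility over $\R$. If $k$ is odd, changing the sign of $a_1$ maps $\Sigma\setminus\Sigma'$ injectively into $\Sigma'$. In both cases $|\Sigma|\le2|\Sigma'|$.

For $a\in\Sigma'$ we have $R_a(\T)=0$. Lemmas~\ref{major} and~\ref{variance} then give
$$|\Sigma'|\,L^2Q^{-\frac1{2k}}\le\sum_{|a|\le A}|R_a(\T)-R_a(\fM)|^2\ll A^sL^2Q^{-\frac1k},$$
so $|\Sigma|\ll A^sQ^{-1/(2k)}$. As $Q$ and $H$ are fixed positive powers of $2A$, the theorem follows.\qed

\section{Further questions}\label{questions}

\subsection{The two remaining cases:} Our proof needs an exponent $r$ with $k+2<r<s$, and Theorem~\ref{moment} is false for $1\le r<k+2$. Indeed, for $c=2n$ we have
$$\int_{\T^2}M_{n,n,c}^r\geq\int_{\T^2}M_{n,n,c}=2P^{-2n}|\cA_n|^2\gg(\log P)^{-2n},$$
whereas $P^K(V^2+V)$ is bounded by a negative power of $P$ once $n$ is large. The cases $s=k+1$ and $s=k+2$, which include diagonal cubic surfaces, therefore call for a different idea.

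\subsection{Counting all solutions:} We count only solutions whose coordinates have no large prime factor. Does the analogue of Theorem~\ref{moment} hold when $\cA_n$ is replaced by a full interval of integers? This would be a step towards the Hardy--Littlewood asymptotic formula for almost all equations in $k+3$ variables.

\subsection{Systems of equations:} For a system of $R$ diagonal equations of degree $k$, the Fano range is $s>Rk$. It would be interesting to know whether almost all such systems satisfy the Hasse principle when $s\geq Rk+O_R(1)$.

\end{document}
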